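\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{hyperref}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cD{\mathcal{D}}
\def\cH{\mathcal{H}}
\def\cK{\mathcal{K}}
\def\cM{\mathcal{M}}
\def\cN{\mathcal{N}}
\def\cR{\mathcal{R}}
\def\cY{\mathcal{Y}}
\def\cZ{\mathcal{Z}}
\def\Om{\Omega}
\def\om{\omega}
\def\eps{\varepsilon}
\def\ph{\varphi}
\def\wt{\widetilde}
\def\ov{\overline}
\def\ii{\mathrm{i}}
\def\rot{\operatorname{rot}}
\def\dist{\operatorname{dist}}
\newcommand{\sk}[2]{\langle #1,#2\rangle}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{corollary}[prop]{Corollary}
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{assumption}[prop]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[prop]{Definition}
\newtheorem{remark}[prop]{Remark}
\numberwithin{equation}{section}

\title[Strange attractors for the Navier--Stokes equations]{Strange attractors and universality for the Navier--Stokes equations with Hodge, Navier, and Robin boundary conditions}
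\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, under slip type boundary conditions, the Navier--Stokes equations with a time independent force can follow any finite dimensional dynamics, up to an arbitrarily small $C^1$-error, on an attracting invariant manifold. In particular they have strange attractors. For Hodge conditions and nearby Robin conditions this holds in every planar uniform $C^{2,1}$-domain, bounded or not, that has enough holes and satisfies Poincar\'e's inequality. The force can be arbitrarily small and supported in any given disc. Three holes suffice for the Lorenz attractor. For Navier conditions we construct smooth bounded domains in $\R^3$ in which the prescribed dynamics takes place on an inertial manifold that attracts all Leray--Hopf solutions.
\end{abstract}

\maketitle

\section{Introduction}

The linear theory of viscous flow along slippery walls is by now well developed. For Stokes operators with Hodge, Navier, and Robin boundary conditions on uniform $C^{2,1}$-domains, analyticity of the semigroup is due to Hobus and Saal \cite{HS} and boundedness of the $H^\infty$-calculus to Kunstmann \cite{Ku}, under suitable assumptions if the exponent is not $2$. The results of \cite{Ku} concern shifted operators $\delta+A$ and give control on finite time intervals. In this paper we ask what the nonlinear flow can do as $t\to\infty$ if the force does not depend on time. The answer comes from the bottom of the spectrum, which the shift conceals. The flow can do anything that an ordinary differential equation can do robustly.

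Ruelle and Takens \cite{RT} proposed in 1971 that the Navier--Stokes equations have strange attractors, and a rigorous justification is among the problems listed by Yudovich \cite{Yu}. To our knowledge no example has been established in dimension two or three with a time independent force. Periodic orbits have been verified with computer assistance \cite{BBLV}, and strange attractors are known for parabolic equations with periodic kicks \cite{LWY}. Universality theorems are available for scalar parabolic equations \cite{Po}, for a Boussinesq system \cite{Va}, and for the Euler equations on manifolds of high dimension \cite{Tao18}, \cite{TdL}. Constructions of universal computation such as \cite{OA} concern particle paths, whereas we study the evolution of the velocity field itself.

Our first main result, Theorem~\ref{thm:hodge}, deals with Hodge conditions in a \emph{given} planar domain with $n$ holes, for instance a disc or an infinite channel with $n$ obstacles. Every vector field in dimension less than $n$ is realized, up to a small $C^1$-perturbation, on an attracting invariant manifold. The same holds for vector fields in dimension $n$ whose first equation is $\dot y_1=y_2$. Hence the Lorenz attractor occurs in every such domain with at least three holes (Corollary~\ref{cor:strange}). The conclusions are stable under perturbations of the force and of the boundary condition.

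Our second main result, Theorem~\ref{thm:navier}, deals with Navier conditions with a given positive friction coefficient in dimension three. Here we also choose the domain, and the conclusion is global. Every Leray--Hopf solution is eventually strong and converges exponentially to a trajectory of the prescribed system, again slightly perturbed. Such a manifold is called an inertial manifold. For general domains and forces its existence is open even in the plane, see \cite{Ze}.

The paper is organized as follows. Section~\ref{sec:prelim} fixes the setting and the notion of realization. In Section~\ref{sec:hodge} we reduce the planar problem to the kernel of the Hodge Stokes operator. The strategy of prescribing jets on a centre manifold is that of Pol\'a\v cik \cite{Po}. The new step is Proposition~\ref{prop:indep}, proved by complex analysis, which says that the energy identity is the only restriction on these jets.

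In Section~\ref{sec:array} we study the Stokes operator with Navier conditions on a cubic array of slightly dented balls. The fluid in each ball behaves like an Euler top. This is classical for ellipsoids and underlies the systems of hydrodynamic type in \cite{GDO}; for stress-free walls see \cite{VC}. Small windows make neighbouring tops roll on each other, as solid spheres do in the bearings of \cite{MHR}. In Section~\ref{sec:global} we show that the resulting quadratic systems are universal. We use the rotor gates of Tao \cite{Tao16} and ideas from approximation by neural networks \cite{Ba}, \cite{FN}. Auxiliary results are collected in an appendix.

We also point out what is not proved. The flows we construct have small Reynolds number, and their complexity is made possible by very small eigenvalues of the Stokes operator. Our methods give nothing for no-slip conditions.

\subsection*{Notation}
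Functions are real-valued, except for the holomorphic functions in Section~\ref{sec:hodge}. We write $\sk{\cdot}{\cdot}$ and $\|\cdot\|$ for the scalar product and norm of $L^2(\Om)$, and $\|\cdot\|_q$ for the norm of $L^q(\Om)$. In the plane, $u^\perp=(-u_2,u_1)$, $\nabla^\perp\psi=(\nabla\psi)^\perp$, and $\rot u=\partial_1u_2-\partial_2u_1$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Boundary conditions and Stokes operators}
Let $\Om\subseteq\R^d$, $d\in\{2,3\}$, be a uniform $C^{2,1}$-domain (see \cite[Definition~2.1]{Ku}) with outer normal $\nu$. For $f\in L^2(\Om)^d$ independent of time we consider
\begin{equation}\label{eq:NS}
\partial_tu-\Delta u+(u\cdot\nabla)u+\nabla p=f,\quad \operatorname{div}u=0\ \text{ in }\Om,\qquad \nu\cdot u=0\ \text{ on }\partial\Om .
\end{equation}
Put $D(u)=\frac12(\nabla u+\nabla u^T)$ and $D_-(u)=\nabla u-\nabla u^T$. For $d=2$ we add the \emph{Robin condition} $D_-(u)\nu=[Bu]_{\tan}$ with a bounded matrix function $B$. The case $B=0$, that is $\rot u=0$ on $\partial\Om$, is the \emph{Hodge condition}. For $d=3$ we take $\Om$ bounded and add the \emph{Navier condition} $2[D(u)\nu]_{\tan}+\alpha u=0$ with a constant $\alpha>0$.

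Let $H=L^2_\sigma(\Om)$ be the closure in $L^2$ of the space $C^\infty_{c,\sigma}(\Om)$ of solenoidal test fields, and let $V=H\cap W^{1,2}(\Om)^d$. The boundary conditions are understood weakly, through the forms
\[
\int_\Om\rot u\,\rot\ph+\int_{\partial\Om}Bu\cdot\ph\qquad\text{and}\qquad 2\int_\Om D(u):D(\ph)+\alpha\int_{\partial\Om}u\cdot\ph
\]
on $V$, respectively. We denote by $A$ the operator in $H$ associated with the Hodge form or the Navier form. It is self-adjoint and non-negative, and $D(A^{1/2})=V$. In the Hodge case $D(A)\subseteq W^{2,2}(\Om)^2$, see \cite[Propositions 3.4 and 4.9]{Ku}. For $u,\ph\in V$, integration by parts gives
\begin{equation}\label{eq:tri}
\int_\Om(u\cdot\nabla)u\cdot\ph=2\int_\Om D(u)u\cdot\ph=-\int_\Om u\otimes u:D(\ph).
\end{equation}
For $d=2$ this also equals $\int_\Om(\rot u)\,u^\perp\cdot\ph$.

By interpolation $D(A^{1/4})\subseteq L^3$, so the nonlinearity is a bounded quadratic map from $V$ to the dual of $D(A^{1/4})$. Hence \eqref{eq:NS} is locally well-posed in $V$ \cite[Chapter~3]{He}, and we call these solutions \emph{strong}. For $d=3$, a \emph{Leray--Hopf solution} is a weak solution in $L^\infty_{\rm loc}([0,\infty);H)\cap L^2_{\rm loc}([0,\infty);V)$ that satisfies the energy inequality from almost every initial time. By the usual weak-strong uniqueness argument it coincides with the strong solution starting at such a time, as long as the latter exists.

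\subsection{Realization of vector fields}
A \emph{model} $(\cB,X)$ consists of the closure $\cB\subseteq\R^m$ of a bounded open set with smooth boundary and a $C^1$ vector field $X$ on $\cB$ that points strictly inward on $\partial\cB$.

\begin{definition}\label{def:real}
An autonomous evolution equation in a Banach space \emph{realizes $(\cB,X)$ within $\eta$} if there are a model $(\cB,\wt X)$ with $\|\wt X-X\|_{C^1}<\eta$, a $C^1$-embedding $\Phi$ of $\cB$ into that space, and constants $c,C,\gamma>0$ with the following properties.
\begin{itemize}
\item[(i)] For every trajectory $y$ of $\wt X$, the function $t\mapsto\Phi(y(ct))$ is a solution.
\item[(ii)] Every solution $u$ that starts in a certain open set containing $\Phi(\operatorname{int}\cB)$ is global, and for some trajectory $y$ of $\wt X$ it satisfies
\[
\|u(t)-\Phi(y(ct))\|\le Ce^{-\gamma t}\dist(u(0),\Phi(\cB)),\qquad t\ge0.
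\]
\end{itemize}
The realization is \emph{global} if, in addition,
\begin{itemize}
\item[(iii)] for every solution $u$ there are $t_0$ and a trajectory $y$ of $\wt X$ such that $\|u(t_0+t)-\Phi(y(ct))\|=O(e^{-\gamma t})$.
\end{itemize}
For \eqref{eq:NS} the space and the norm are those of $V$, and (iii) refers to all Leray--Hopf solutions.
\end{definition}

Realizations can be composed, and so can global ones. An \emph{attractor} is a compact invariant set with a dense orbit that attracts a neighbourhood of itself uniformly. By (i) and (ii), $\Phi$ maps attractors of $\wt X$ to attractors of the equation.

\section{The Navier--Stokes equations with Hodge boundary conditions}\label{sec:hodge}

Throughout this section we assume the following.

\begin{assumption}\label{ass}
$\Om\subseteq\R^2$ is a uniform $C^{2,1}$-domain, $\|\phi\|\le C\|\nabla\phi\|$ for all $\phi\in W^{1,2}_0(\Om)$, and $\R^2\setminus\Om$ has exactly $n$ bounded components (holes), where $1\le n<\infty$.
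\end{assumption}

\subsection{The reduced equation}
Let $\Gamma_1,\dots,\Gamma_n$ be the boundaries of the holes and $\Gamma_0$ the rest of $\part\Om$. Choose $\chi_j\in C_c^\infty(\R^2)$ equal to $1$ near the $j$-th hole and to $0$ near the remainder of $\R^2\setminus\Om$. Let $\psi_j$ be the harmonic function in $\chi_j+W_0^{1,2}(\Om)$. For $x\in\R^n$ put
\[
\psi_x=\sum_jx_j\psi_j,\qquad h_x=\nabla^\perp\psi_x,\qquad \cH=\{h_x:x\in\R^n\}.
\]
The elements of $C^\infty_{c,\sigma}(\Om)$ are the fields $\nabla^\perp\phi$ with $\phi\in C_c^\infty(\Om)+\operatorname{span}\{\chi_j\}$. By Poincar\'e's inequality we obtain the orthogonal decomposition
\[
H=\cH\oplus\nabla^\perp W_0^{1,2}(\Om).
\]
On $\cH$ the Hodge form vanishes. For $u=\nabla^\perp\phi\in V$ in the second summand we have $\|\rot u\|=\|\Delta\phi\|\ge c\|u\|$. Thus $0$ is an isolated eigenvalue of $A$ with eigenspace $\cH$, and $\cH\subseteq W^{2,2}\subseteq L^\infty$. Every $h\in\cH$ is a stationary solution for $f=0$, $B=0$.

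We regard $(f,B)\in L^2(\Om)\times L^\infty(\partial\Om)$ as a parameter and treat the boundary integral as part of the nonlinearity. This is allowed since $D(A^{3/8})\subseteq H^{3/4}(\Om)^2$ has traces in $L^2(\partial\Om)$. Proposition~\ref{prop:centre} provides an attracting centre manifold $u=h+\Psi(h,f,B)$, $h\in\cH$, on which
\begin{equation}\label{eq:red}
\dot h=\cR(h,f,B).
\end{equation}
Here $\Psi$ and $\cR$ are of class $C^2$, and $\Psi(h,0,0)=0$, $\cR(h,0,0)=0$ for small $h$. For $g\in C_c^\infty(\Om)^2$ we put $X_g(h)=\partial_f\cR(h,0,0)g$. Then
\begin{equation}\label{eq:avg}
\delta^{-1}\cR(\cdot,\delta g,0)\to X_g\quad\text{in $C^1$ near $0$, as $\delta\to0$.}
\end{equation}

To compute $X_g$, let $T_x\phi\in W_0^{1,2}(\Om)$ be the solution of $-\Delta T_x\phi=h_x\cdot\nabla\phi$. For $\xi\in\R^n$ and small $x$ put
\[
\Theta_k(x,\xi)=T_x^k\psi_\xi,\qquad \Theta(x,\xi)=\sum_{k\ge0}\Theta_k(x,\xi).
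\]
The series converges in $W^{1,2}(\Om)$, and $\Delta\Theta+h_x\cdot\nabla\Theta=0$.

\begin{lemma}\label{lem:Xg}
For small $x$ we have $\sk{X_g(h_x)}{h_\xi}=\int_\Om g\cdot\nabla^\perp\Theta(x,\xi)$.
\end{lemma}

\begin{proof}
Invariance of the manifold means that $u=h+\Psi(h,f,0)$ satisfies
\[
\sk{(I+\partial_h\Psi)\cR}{\ph}+\int_\Om\rot u\,(\rot\ph+u^\perp\cdot\ph)=\sk f\ph,\qquad\ph\in V.
\]
Differentiate at $f=0$ in the direction $g$. With $v=\partial_f\Psi(h,0,0)g$ we get
\[
\sk{X_g(h)}{\ph}+\int_\Om\rot v\,(\rot\ph+h^\perp\cdot\ph)=\sk g\ph .
\]
For $h=h_x$ and $\ph=\nabla^\perp\Theta(x,\xi)\in V$ the last bracket vanishes. Moreover $\ph-h_\xi\in\nabla^\perp W_0^{1,2}(\Om)$ is orthogonal to $X_g(h)\in\cH$.
\end{proof}

\subsection{Realization of jets}
Let $\cY_0$ be the space of linear forms in $\xi$. For $k\ge1$ let $\cY_k$ be the span of the products $p(x)\beta(x,\xi)$, where $p$ is a homogeneous polynomial of degree $k-1$ and $\beta$ is an antisymmetric bilinear form. The function $\nabla^\perp\psi_x\cdot\nabla\psi_\xi$ is antisymmetric in $(x,\xi)$. Hence $\Theta_k$ is a function on $\Om$ with values in $\cY_k$. This expresses that the nonlinearity conserves energy.

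\begin{prop}\label{prop:indep}
Let $O\subseteq\Om$ be open and non-empty, and let $K\ge0$. If $\cD$ is a linear functional on $\cY_0\oplus\dots\oplus\cY_K$ and $\sum_{l\le K}\cD\Theta_l$ is constant on $O$, then $\cD=0$.
\end{prop}

We first need a monodromy lemma. Identify $\R^2$ with $\C$ and write $\partial,\bar\partial$ for the Wirtinger derivatives. On a disc in $\Om$ choose holomorphic functions $F_j$ with $\operatorname{Re}F_j=\psi_j$. Put $F=(F_1,\dots,F_n)$ and $F_x=\sum_jx_jF_j$. The derivatives $F_j'=2\partial\psi_j$ are holomorphic on all of $\Om$. Let $\cM$ be the space of functions $\sum_jF_j'\,Q_j(F)$ on the disc, with complex polynomials $Q_j$.

\begin{lemma}\label{lem:mono}
If $\sum_jF_j'Q_j(F)$ extends to a real analytic function on $\Om$, then all $Q_j$ are constant. The monomials $F^\gamma$, $\gamma\in\mathbb N_0^n$, are linearly independent.
\end{lemma}

\begin{proof}
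Continuation around the $p$-th hole adds $\pm\ii\int_{\Gamma_p}\partial_\nu\psi_j=\pm\ii\,\Pi_{jp}$ to $F_j$, where $\Pi_{jp}=\sk{\nabla\psi_j}{\nabla\psi_p}$. The matrix $\Pi$ is invertible. In particular the $F_j'$ are linearly independent over $\C$. For fixed $z$ the polynomial $\zeta\mapsto\sum_jF_j'(z)Q_j(\zeta)$ is constant on $F(z)+\ii\Pi\mathbb Z^n$, hence on $\C^n$. Therefore $Q_j(\zeta)=Q_j(0)$ for all $j$ and $\zeta$. If $Q(F)=0$, apply this to $F_1'Q(F)$ to get $Q=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:indep}]
\emph{Step 1: A local formula.} Put $G=\frac\ii4F_x$. The equation $-\Delta\Theta_l=h_x\cdot\nabla\Theta_{l-1}$ reads
\[
\partial\bar\partial\Theta_l=G'\,\bar\partial\Theta_{l-1}+\ov{G'}\,\partial\Theta_{l-1}.
\]
We claim that on the disc
\begin{equation}\label{eq:loc}
\Theta_l=2\operatorname{Re}\sum_{j=0}^l\ov G^{\,j}a_{l,j},
\end{equation}
where $a_{l,j}$ is holomorphic in $z$, linear in $\xi$, a homogeneous polynomial of degree $l-j$ in $x$, and
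\begin{equation}\label{eq:rec}
a_{l,l}=\frac{F_\xi}{2\,l!},\qquad a_{l,j}'=G'a_{l-1,j}+\frac1j\,a_{l-1,j-1}'\quad(1\le j<l).
\end{equation}
Indeed, suppose \eqref{eq:loc} holds for $l-1$ and define $a_{l,j}$, $j\ge1$, by \eqref{eq:rec}. Then $2\operatorname{Re}\sum_{j\ge1}\ov G^{\,j}a_{l,j}$ solves the equation for $\Theta_l$. The difference is harmonic, and this defines $a_{l,0}$. As the disc is arbitrary, $\Theta_l$ is real analytic in $\Om$. Induction in \eqref{eq:rec} shows that, as a polynomial in $(x,\xi)$,
\begin{equation}\label{eq:sub}
a_{k,k-1}'-\frac{a_{1,0}'}{(k-1)!}\quad\text{has coefficients in $\cM$}\qquad(k\ge1).
\end{equation}

\emph{Step 2: Reduction to $\Theta_1$.} The function $\sum_l\cD\Theta_l$ is constant on $\Om$ by analyticity. It vanishes on $\Gamma_0\ne\emptyset$, so it is zero. Suppose $\cD\ne0$, and let $k$ be the largest index with $\cD|_{\cY_k}\neq0$. Then $k\ge1$, since the $\psi_j$ are linearly independent. Extend $\cD$ to a real functional on all polynomials in $(x,\xi)$ that are linear in $\xi$, in such a way that it vanishes on terms of degree $>k$ in $x$. Then extend it complex linearly.

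By \eqref{eq:loc} we have $\sum_\gamma\big(\ov{F^\gamma}\,\alpha_\gamma+F^\gamma\,\ov{\alpha_\gamma}\big)=0$, where the holomorphic functions $\alpha_\gamma$ are defined by
\[
\sum_\gamma\zeta^\gamma\alpha_\gamma=\sum_{j\le l\le k}\big(-\tfrac\ii4\big)^j\,\cD\big[(\zeta\cdot x)^ja_{l,j}\big],\qquad\zeta\in\C^n.
\]
In an identity between real analytic functions we may treat $z$ and $\bar z$ as independent variables. Since the $F^\gamma$ are linearly independent, it follows that each $\alpha_\gamma$ is a polynomial in $F$. We take the terms of degree $k-1$ in $\zeta$ and put $\zeta=b\in\R^n$. This shows that
\[
\cD\big[(b\cdot x)^{k-1}(a_{k,k-1}+a_{k-1,k-1})\big]
\]
is a polynomial in $F$, so its derivative lies in $\cM$. For bilinear forms $\beta(x,\xi)$ put $c(\beta)=\cD[(b\cdot x)^{k-1}\beta]$. By \eqref{eq:rec} and \eqref{eq:sub} we obtain $c(a_{1,0}')\in\cM$.

\emph{Step 3: The boundary condition.} The real function $w=c(\Theta_1)$ is $C^1$ up to the boundary and vanishes on $\partial\Om$. From \eqref{eq:loc} we compute
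\[
\partial\Theta_1=a_{1,0}'+\tfrac\ii8\big(F_x'\ov{F_\xi}-F_\xi'\ov{F_x}\big).
\]
Put $\hat c_{jp}=c(x_j\xi_p-x_p\xi_j)\in\R$ and use $\ov{F_p}=2\psi_p-F_p$. We find
\[
\partial w-\frac\ii4\sum_{j,p}\hat c_{jp}F_j'\psi_p\in\cM .
\]
The left-hand side is real analytic on $\Om$. By Lemma~\ref{lem:mono} it equals $\sum_jQ_jF_j'$ with constants $Q_j\in\C$. On $\partial\Om$ we have $2\partial w=\bar\nu\,\partial_\nu w$ and $F_j'=\bar\nu\,\partial_\nu\psi_j$. Taking imaginary parts after division by $\bar\nu$, we get
\[
\sum_j\big(\tfrac14\hat c_{jp}+\operatorname{Im}Q_j\big)\,\partial_\nu\psi_j=0\quad\text{on }\Gamma_p,\qquad p=0,\dots,n,
\]
where $\hat c_{j0}:=0$. If $\partial_\nu\psi_x=0$ on $\Gamma_p$, then $\psi_x$ is constant by uniqueness for the Cauchy problem, and so $x=0$. Hence all the coefficients vanish. The case $p=0$ gives $\operatorname{Im}Q_j=0$, and the other cases give $\hat c=0$.

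Thus $\cD$ annihilates $(b\cdot x)^{k-1}\beta$ for all $b\in\R^n$ and all antisymmetric $\beta$. These products span $\cY_k$, which contradicts the choice of $k$.
\end{proof}

The spaces $\cY_k$ are invariant under linear changes of coordinates. From now on we identify $\cH$ with $\R^n$ by an orthonormal basis, and we identify a vector field $Z$ with the function $Z(x)\cdot\xi$. Then $\cY_0\oplus\dots\oplus\cY_K$ consists of the fields
\begin{equation}\label{eq:Z}
Z(x)=Z_0+\sum_{j<l}p_{jl}(x)(x_je_l-x_le_j)
\end{equation}
with $Z_0\in\R^n$ and polynomials $p_{jl}$ of degree $<K$.

\begin{corollary}\label{cor:poly}
Let $Z$ be as in \eqref{eq:Z} and let $O\subseteq\Om$ be open and non-empty. There are $g_r\in C_c^\infty(O)^2$, $r>0$, such that $r^{-K}X_{g_r}(rx)\to Z(x)$ in $C^1_{\rm loc}(\R^n)$ as $r\to0$.
\end{corollary}

\begin{proof}
By Lemma~\ref{lem:Xg} the Taylor polynomial of degree $K$ of $X_g$ is $\int g\cdot\nabla^\perp\sum_{l\le K}\Theta_l$. A functional that annihilates these polynomials for all $g\in C_c^\infty(O)^2$ is zero, by Proposition~\ref{prop:indep} applied to a disc in $O$. So they fill $\cY_0\oplus\dots\oplus\cY_K$. Let $Z_k$ be the homogeneous part of $Z$ of degree $k$. Choose $g^k$ with $X_{g^k}=Z_k+O(|x|^{K+1})$, and put $g_r=\sum_kr^{K-k}g^k$.
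\end{proof}

\subsection{Prescribed dynamics}
We can now prove the main result on planar domains.

\begin{theorem}\label{thm:hodge}
Let $\Om$ satisfy Assumption~\ref{ass}, let $O\subseteq\Om$ be open and non-empty, and let $\eta>0$. Let $(\cB,X)$ be a model in $\R^m$, where either
\begin{itemize}
\item[(a)] $m<n$, or
\item[(b)] $m=n\ge2$ and $X_1(y)=y_2$.
\end{itemize}
Then there is $g\in C_c^\infty(O)^2$ such that, for all sufficiently small $\delta>0$, the equations \eqref{eq:NS} with Hodge boundary conditions and $f=\delta g$ realize $(\cB,X)$ within $\eta$. For each such $\delta$ this remains true for all $f$ near $\delta g$ in $L^2$ and all Robin conditions with sufficiently small $\|B\|_{L^\infty(\partial\Om)}$.
\end{theorem}

\begin{proof}
\emph{Step 1.} Let $Y$ be a $C^1$ vector field on $\R^n$ with $Y_1(y)=y_2$, and let $\cK$ be a closed ball. We show that, in suitable coordinates $y\in\cK$ and after multiplication by a positive constant, the reduced field in \eqref{eq:red} is as close to $Y$ in $C^1(\cK)$ as we wish.

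For small $\sigma>0$ the map
\[
\kappa(y)=\Big(\big(1+2\sigma y_1-\sigma^2\textstyle\sum_{j\ge2}y_j^2\big)^{1/2},\ \sigma y_2,\ \dots,\ \sigma y_n\Big)
\]
is a diffeomorphism from a neighbourhood of $\cK$ into $\{x_1>1/2\}$. We have $|\kappa(y)|^2=1+2\sigma y_1$. The push-forward $Z_*$ of $Y$ therefore satisfies $x\cdot Z_*(x)=\sigma y_2=x_2$. Hence
\[
Z_*=e_2+\sum_{j\ge2}\phi_j(x)(x_1e_j-x_je_1),\qquad\phi_j=(Z_*-e_2)_j/x_1 .
\]
Approximate the $\phi_j$ by polynomials in $C^1(\kappa(\cK))$. This gives a field $Z$ of the form \eqref{eq:Z}. Take $g=g_r$ from Corollary~\ref{cor:poly} with $r$ small, and then take $\delta$ small. By \eqref{eq:avg}, in the coordinates $h=r\kappa(y)$ equation \eqref{eq:red} becomes
\[
\dot y=\delta r^{K-1}\,\wt Y(y),
\]
with $\wt Y$ arbitrarily close to $Y$ in $C^1(\cK)$. Since $\cR$ is $C^2$, this persists under small changes of $(f,B)$.

For small $r$ and $\delta$, the part of the centre manifold over $r\kappa(\cK)$ lies in the open ball in which Proposition~\ref{prop:centre} does not modify the equation. By \eqref{eq:track}, every solution of \eqref{eq:NS} that starts close to a trajectory of $\wt Y$ is shadowed by a trajectory of $\wt Y$ starting nearby, provided the latter stays in $\cK$.

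\emph{Step 2.} In case (b) extend $X$ to a field $Y$ as in Step~1 and take $\cK$ with $\cB\subseteq\operatorname{int}\cK$. This proves the assertion.

In case (a) we may assume that $X$ is smooth on $\R^m$. Consider the system for $(s,b,b')\in\R^m\times\R\times\R^{n-m-1}$ given by
\[
\dot s_1=\mu b,\qquad \dot s_j=\mu X_j(s)\quad(2\le j\le m),\qquad \dot b=X_1(s)-b,\qquad \dot b'=-b'.
\]
By Lemma~\ref{lem:slow} we can fix $\mu>0$ such that this system, and every system close to it in $C^1$ on a certain ball, realizes $(\cB,X)$ within $\eta$ by solutions that stay in this ball. In linear coordinates with $y_1=s_1$ and $y_2=\mu b$, the system is of the type treated in Step~1. Composing the two realizations finishes the proof.
\end{proof}

\begin{corollary}\label{cor:strange}
Let $\Om$ satisfy Assumption~\ref{ass} and let $O\subseteq\Om$ be a disc. For suitable forces $f\in C_c^\infty(O)^2$, arbitrarily small in any given $C^k$-norm, the equations \eqref{eq:NS} with Hodge boundary conditions have
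\begin{itemize}
\item[(i)] an attractor that is orbit equivalent to any prescribed hyperbolic attractor of a flow in $\R^{n-1}$;
\item[(ii)] a strange attractor of Lorenz type, if $n\ge3$.
\end{itemize}
These attractors persist under small changes of $f$ and $B$.
\end{corollary}

\begin{proof}
A hyperbolic attractor has a trapping neighbourhood with smooth boundary. It persists, up to orbit equivalence, under $C^1$-small perturbations \cite[Chapter~18]{KH}. This gives (i).

The Lorenz field with the classical parameters points inward on a large ellipsoid. It has a strange attractor by Tucker's theorem \cite{Tu}, and this attractor is $C^1$-robust, see \cite{AP}. The first Lorenz equation is $\dot\xi_1=10(\xi_2-\xi_1)$. In the coordinates $y=(\xi_1,10(\xi_2-\xi_1),\xi_3)$ it reads $\dot y_1=y_2$. Apply Theorem~\ref{thm:hodge}(b) if $n=3$, and (a) if $n>3$.
\end{proof}

\begin{remark}
For small forces and small solutions the number three is optimal. If $n\le2$, then by Proposition~\ref{prop:centre} such solutions are asymptotic to trajectories of an ordinary differential equation in dimension at most two.
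\end{remark}

\section{The Stokes operator with Navier conditions on arrays of balls}\label{sec:array}

Let $N\ge2$. We consider systems for $z=(z^1,z^2,z^3)\in\R^{3N}$ of the form
\begin{equation}\label{eq:T}
\dot z=T(z):=-z+\mathsf f+Q(z),\qquad z'\cdot Q(z)=\sum_{i,j,k=1}^N\big(c^1_{ijk}z'^1_iz^2_jz^3_k+c^2_{ijk}z^1_iz'^2_jz^3_k+c^3_{ijk}z^1_iz^2_jz'^3_k\big),
\end{equation}
where $\mathsf f\in\R^{3N}$ and $c^1_{ijk}+c^2_{ijk}+c^3_{ijk}=0$. Then $z\cdot Q(z)=0$. So $(\cZ,T)$ is a model for every closed ball $\cZ$ about $0$ of radius greater than $|\mathsf f|$.

The aim of this section is to realize $(\cZ,T)$ globally. We use a large parameter $R$ and put
\[
h=e^{-R^{10}},\qquad \eps^2=\frac h{|\log h|}=hR^{-10},\qquad \alpha=R^2\eps^2=hR^{-8}.
\]
Constants may depend on $T$ and $\cZ$, but not on $R$.

\subsection{The domain}
For $I=(i,j,k)\in\{1,\dots,N\}^3$ let $B_I$ be the open unit ball with centre $2I$. We open a window at each point where two balls touch.

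Near such a point we use orthonormal coordinates $y=(y_1,y')$ in which the two balls are $\{\pm y_1>b(|y'|)\}$, where $b(t)=1-\sqrt{1-t^2}$. Fix a smooth non-decreasing function $\sigma$ with $\sigma(t)=t$ for $t\le\frac12$ and $\sigma(t)=1$ for $t\ge1$. We replace the wall $\{|y_1|\le b(|y'|)\}$ between the balls by the smaller set
\[
\big\{|y'|\ge h,\ \ y_1^2\le b(|y'|)^2\,\sigma\big((|y'|-h)/h^2\big)\big\}.
\]
The part removed from the wall is called a \emph{bridge}. It lies in $\{|y'|\le h+h^2,\ |y_1|\le h^2\}$. The union $\Om_0$ of all balls and bridges is a bounded $C^\infty$-domain.

Put $M=8\pi N^2/15$ and
\[
\om_I(z)=\big((-1)^{j+k}z_i^1,\ (-1)^{k+i}z_j^2,\ (-1)^{i+j}z_k^3\big).
\]
The families $(\om_I(z))_I$ are precisely the solutions of the rolling conditions
\begin{equation}\label{eq:roll}
(\om_I+\om_{I'})\times(I'-I)=0\qquad\text{for }|I-I'|=1 .
\end{equation}
Since $c_I^1+c_I^2+c_I^3=0$, there is a traceless diagonal matrix $J_I$ with
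\[
\om\times J_I\om=M\,(c_I^1\om_2\om_3,\ c_I^2\om_3\om_1,\ c_I^3\om_1\om_2).
\]
The product of the three signs in $\om_I(z)$ is $1$. Hence
\begin{equation}\label{eq:sums}
\frac{8\pi}{15}\sum_I\om_I(z)\cdot\om_I(z')=Mz\cdot z',\qquad \sum_I\om_I(z')\cdot\big(\om_I(z)\times J_I\om_I(z)\big)=Mz'\cdot Q(z).
\end{equation}

Next we dent the balls. Choose a smooth field $W_I=\operatorname{curl}a_I$, with $a_I$ supported in the ball of radius $\frac14$ about $2I+(1,1,1)/\sqrt3$, such that
\begin{equation}\label{eq:dent}
\int_{\partial B_I}|\om\times\nu|^2\,W_I\cdot\nu=\om\cdot J_I\om,\qquad\om\in\R^3 .
\end{equation}
This is possible for the following reason. The left-hand side equals $-\int(\om\cdot\nu)^2W_I\cdot\nu$, which is a traceless quadratic form. Suppose a traceless symmetric matrix $S$ is orthogonal to all these forms. By Stokes' theorem $\nu\cdot S\nu$ is then constant on an open part of the sphere, and so $S=0$.

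Let $\Xi$ be the time-$\eps$ flow of $\sum_IW_I$, and put
\[
\Om=\Xi(\Om_0),\qquad G_I=\Xi(B_I),\qquad \xi_{I,\om}=\Xi_*\big(\om\times(x-2I)\big).
\]
The map $\Xi$ preserves volume and is the identity near the bridges. The sets $G_I$ are convex for large $R$. The field $\xi_{I,\om}$ is solenoidal in $G_I$ and tangential on $\partial G_I$, and $D(\xi_{I,\om})=O(\eps|\om|)$.

\subsection{The bottom of the spectrum}
We first show that fields of small strain nearly satisfy \eqref{eq:roll}.

\begin{lemma}\label{lem:korn}
For $U\in V$ there are $\om_I\in\R^3$ such that $\varrho_I(x)=\om_I\times(x-2I)$ satisfies
\[
\|U-\varrho_I\|_{W^{1,2}(G_I)}+\|U-\varrho_I\|_{L^6(\beta)}\le C\|D(U)\|
\]
for each bridge $\beta$ adjacent to $G_I$. Moreover, there is $z\in\R^{3N}$ with $|\om_I-\om_I(z)|\le Ch^{-1/2}\|D(U)\|$ for all $I$.
\end{lemma}

\begin{proof}
Proposition~\ref{prop:korn} on $G_I$ gives the first estimate with a rigid motion $b_I+\varrho_I$. On a fixed open part of $\partial B_I$ we have $\nu\cdot U=\nu\cdot\varrho_I=0$. The trace inequality then yields $|b_I|\le C\|D(U)\|$.

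Consider a contact point $p$ between $B_I$ and $B_{I'}$. Let $B^\pm$ be the ball of radius $h/2$ about $y=(\pm4h,0)$. Let $y$ be a point of the bridge with $\pm y_1\ge0$, or a point with $|y|<h/2$. Along each segment from $y$ to $B^\pm$ the coordinate $\pm y_1$ increases, and $|y'|$ decreases as long as $|y'|\ge h$. The wall becomes thinner as $|y'|$ decreases, so the segment lies in $\Om$.

The union $K^\pm$ of these segments is star-shaped with respect to $B^\pm$. By Proposition~\ref{prop:korn} there are rigid motions $\varrho^\pm$ with $\|U-\varrho^\pm\|_{L^6(K^\pm)}\le C\|D(U)\|$. Any two consecutive members of $\varrho_I,\varrho^-,\varrho^+,\varrho_{I'}$ are thus close to $U$ on a common ball of radius $h/2$. All norms on affine maps are equivalent, so the four maps differ by at most $C\|D(U)\|$ in $L^6(\{|y|<5h\})$.

This gives the estimate on the bridge. It also gives $|\varrho_I(p)-\varrho_{I'}(p)|\le Ch^{-1/2}\|D(U)\|$, which says that the linear system \eqref{eq:roll} holds up to this error.
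\end{proof}

Conversely, rolling motions cost little strain.

\begin{lemma}\label{lem:modes}
There is a linear map $\R^{3N}\ni z\mapsto e_z\in V$ such that, for $|z|\le1$,
\[
\|e_z\|_\infty\le C,\qquad\|D(e_z)\|\le C\eps,
\]
$e_z=\xi_{I,\om_I(z)}$ at all points of $G_I$ whose distance from the contact points exceeds $3h^{3/4}$, and $e_z=0$ on $\partial\Om\setminus\bigcup_I\partial G_I$.
\end{lemma}

\begin{proof}
It suffices to treat a coordinate vector $z$. Then the balls of one layer rotate about the normal $\tau$ of that layer, and all other balls are at rest. In the rotating balls the velocity is $\nabla\psi\times\tau$, where $\psi=\pm\frac12(1-|x-2I|^2)$ with alternating signs. Elsewhere we put $\psi=0$. We modify $\psi$ near the contact points so that it is smooth on $\ov{\Om_0}$ and vanishes on $\partial\Om_0$. Then $e_z=\Xi_*(\nabla\psi\times\tau)$ belongs to $V$.

At a contact with a ball outside the layer, $\tau$ is the $y_1$-direction. We multiply $\psi$ by a cut-off function of $y_1$ that is $0$ for $|y_1|\le h^{3/2}$ and $1$ for $|y_1|\ge2h^{3/2}$. The velocity is multiplied by the same function. It is of size $O(h^{3/4})$ on the affected cap, which has volume $O(h^3)$. So the contribution to $\|D(e_z)\|^2$ is $O(h^{3/2})$.

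At a contact within the layer we have, up to sign, $\psi=-y_1+\frac12\operatorname{sgn}(y_1)|y|^2$. Let $d$ be the distance from the circle $\{y_1=0,\ |y'|=h\}$. Let $\zeta_0$ be smooth with $\zeta_0(t)=\operatorname{sgn}t$ for $|t|\ge1$. Put
\[
\zeta=\zeta_0\Big(\frac{hy_1}{h^2-|y'|^2}\Big)\quad\text{for }|y'|<h,\qquad \zeta=\operatorname{sgn}y_1\quad\text{for }|y'|\ge h .
\]
Choose $\chi(d)$ equal to $0$ for $d\le h^{3/2}$ and to $1$ for $d\ge h^{5/4}$, with $|\chi^{(l)}(d)|\le Cd^{-l}/|\log h|$ for $l=1,2$. We redefine
\[
\psi=\chi(d)\,\big(-y_1+\tfrac12\zeta\,|y|^2\big).
\]
This changes nothing for $|y|\ge3h$. Boundary points with $d\ge h^{3/2}$ lie on the spheres and satisfy $|y'|>h$. Hence $\psi=0$ on $\partial\Om_0$.

For $|y|\le3h$ and $d\ge h^{3/2}$ we have $|\nabla^l\zeta|\le Cd^{-l}$ and $|y_1|+|y|^2\le Cd$. Therefore
\[
|\nabla\psi|\le C,\qquad|\nabla^2\psi|\le C\Big(1+\frac{h^2}{d^2}+\frac1{d\,|\log h|}\Big).
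\]
We integrate the square over $h^{3/2}\le d\le4h$, where the volume element is at most $Ch\,d\,\mathrm dd$. The result is $O(h^3+h^2+h/|\log h|)=O(\eps^2)$.
\end{proof}

Put $\cA=A/(5\alpha)$ and give $V$ the norm
\[
\|U\|_V^2=\|\cA^{1/2}U\|^2=\frac2{5\alpha}\|D(U)\|^2+\frac15\|U\|_{L^2(\partial\Om)}^2 .
\]
In Lemma~\ref{lem:korn} the trace inequality gives $|\om_I|\le C(\|U\|_{L^2(\partial\Om)}+\|D(U)\|)$. Hence
\begin{equation}\label{eq:sob}
\|D(U)\|\le CR\eps\|U\|_V,\qquad |\om_I|+\|U\|_6\le C\|U\|_V,\qquad \|U\|_3\le C\|\cA^{1/4}U\|.
\end{equation}
The last estimate follows from the second by interpolation. Let $P$ be the projection onto the first $3N$ eigenfunctions of $\cA$, and let $p_z=Pe_z$.

\begin{prop}\label{prop:spec}
The first $3N$ eigenvalues of $\cA$ are $1+O(R^{-1})$, and the next one satisfies $\Lambda\ge R^8/C$. For $|z|,|z'|\le1$ we have
\[
\|p_z-e_z\|_V\le CR^{-1},\qquad\|D(p_z)\|\le C\eps,\qquad\sk{p_z}{p_{z'}}=Mz\cdot z'+O(R^{-1}).
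\]
\end{prop}

\begin{proof}
For $U\in V$ take $z$ from Lemma~\ref{lem:korn}. By Lemma~\ref{lem:modes} and \eqref{eq:sob},
\[
\|U-e_z\|\le Ch^{-1/2}\|D(U)\|+C\eps|z|\le CR^{-4}\|U\|_V .
\]
If $U$ is orthogonal to all $e_z$, this gives $\|U\|\le CR^{-4}\|U\|_V$. The min-max principle yields $\Lambda\ge R^8/C$.

Now let $|z|\le1$ and $U\in V$. On the unit ball $B_0$ we have $\int_{B_0}|\om\times x|^2=\frac15\int_{\partial B_0}|\om\times x|^2=\frac{8\pi}{15}|\om|^2$. By the two lemmas, both $\sk{e_z}U$ and $\frac15\int_{\partial\Om}e_z\cdot U$ equal
\[
\frac{8\pi}{15}\sum_I\om_I(z)\cdot\om_I+O(h^{1/2}\|U\|_V).
\]
Moreover $\alpha^{-1}\|D(e_z)\|\,\|D(U)\|\le CR^{-1}\|U\|_V$. Hence
\begin{equation}\label{eq:quasi}
\big|\sk{\cA^{1/2}e_z}{\cA^{1/2}U}-\sk{e_z}U\big|\le CR^{-1}\|U\|_V .
\end{equation}
Taking $U=(I-P)e_z$ and using $\Lambda\ge2$, we get the first estimate. The second follows from it and \eqref{eq:sob}. The third follows from $\sk{e_z}{e_{z'}}=Mz\cdot z'+O(\eps)$, see \eqref{eq:sums}. In particular $z\mapsto p_z$ maps onto $PH$. Finally, \eqref{eq:quasi} with $U=p_{z'}$ gives the assertion on the first $3N$ eigenvalues.
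\end{proof}

\subsection{The inertial form}
We substitute $u(t)=5\alpha\eps^{-1}U(5\alpha t)$ and $f=25\alpha^2\eps^{-1}F$. Then \eqref{eq:NS} becomes
\begin{equation}\label{eq:U}
U'+\cA U+\cN(U,U)=F,
\end{equation}
where, by \eqref{eq:tri}, the symmetric bilinear map $\cN$ is given by
\[
\sk{\cN(U,U)}\ph=\frac2\eps\int_\Om D(U)U\cdot\ph=-\frac1\eps\int_\Om U\otimes U:D(\ph).
\]

\begin{lemma}\label{lem:N}
For $U_1,U_2\in V$ and $|z|,|z'|\le1$ we have
\begin{gather*}
\|\cA^{-1/4}\cN(U_1,U_2)\|\le CR\|U_1\|_V\|U_2\|_V,\qquad \|P\cN(U_1,U_2)\|\le C\|U_1\|_V\|U_2\|_V,\\
\sk{\cN(p_z,p_z)}{p_{z'}}=-Mz'\cdot Q(z)+O(R^{-1}).
\end{gather*}
\end{lemma}

\begin{proof}
The first bound follows from the first formula for $\cN$ and \eqref{eq:sob}. The second follows from the second formula and $\|D(p_z)\|\le C\eps$.

By the second bound we may replace $p_z$ by $e_z$ in the last assertion. By the first formula and $\|D(e_z)\|\le C\eps$ we may then replace $p_{z'}$ by $e_{z'}$. Both errors are $O(R^{-1})$. In the second formula, the neighbourhoods of the contact points contribute $O(h^{9/8})$. So it remains to compute
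\[
-\int_{G_I}\xi_\om\otimes\xi_\om:D(\xi_\tau),\qquad\om=\om_I(z),\quad\tau=\om_I(z'),
\]
where we drop the index $I$ on $\xi$.

Push-forward preserves Lie brackets, so $(\xi_\om\cdot\nabla)\xi_\tau-(\xi_\tau\cdot\nabla)\xi_\om=\xi_{\tau\times\om}$. Also $\int_{G_I}(\xi_\tau\cdot\nabla)\xi_\om\cdot\xi_\om=0$. The expression therefore equals
\[
-\int_{G_I}\xi_\om\cdot\xi_{\tau\times\om}=-\tau\cdot(\om\times J^\eps\om),\qquad\text{where }\ \om\cdot J^\eps\om:=\int_{G_I}|\xi_\om|^2
\]
with $J^\eps$ symmetric. Put $\varrho=\om\times(x-2I)$, so that $(\varrho\cdot\nabla)\varrho=-\frac12\nabla|\varrho|^2$. Two integrations by parts and \eqref{eq:dent} give
\[
\om\cdot J^\eps\om=\int_{B_I}|\varrho+\eps(\varrho\cdot\nabla)W_I|^2+O(\eps^2)=\frac{8\pi}{15}|\om|^2+\eps\,\om\cdot J_I\om+O(\eps^2).
\]
Now sum over $I$ and use \eqref{eq:sums}.
\end{proof}

\begin{prop}\label{prop:array}
Let $(\cZ,T)$ be as above, and let $\alpha_0,\eta>0$. There are a bounded $C^\infty$-domain $\Om\subseteq\R^3$ and $f_0\in C^\infty_{c,\sigma}(\Om)$ such that \eqref{eq:NS} with Navier conditions and friction coefficient $\alpha_0$ realizes $(\cZ,T)$ globally within $\eta$, for all $f$ near $f_0$ in $L^2$.
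\end{prop}

\begin{proof}
Dilating the domain by a factor $\ell$ divides the friction coefficient by $\ell$. So it suffices to treat \eqref{eq:U} for large $R$. Let
\[
F_0=\sum_I\chi_0(|x-2I|)\,\om_I(\mathsf f)\times(x-2I),
\]
where $\chi_0\in C_c^\infty((0,\frac12))$ is normalized so that $\sk{F_0}{e_z}=M\mathsf f\cdot z$. Let $F\in H$ with $\|F-F_0\|\le R^{-1}$. Gradient parts of the force only change the pressure.

\emph{Step 1: Eventual regularity.} Since $\cA\ge\frac12$, a Leray--Hopf solution satisfies $\frac d{ds}\|U\|^2+\|U\|_V^2\le2\|F\|^2$ in integrated form. Fix $K_0$ independent of $R$ with $K_0^2>2\|F\|^2$. There is a time $s_0$ from which the energy inequality holds and at which $\|U(s_0)\|_V\le K_0$.

The strong solution starting from $U(s_0)$ satisfies $\|U\|^2\le2K_0^2$, and hence $\|PU\|_V\le2K_0$. We have
\[
\int_0^\infty\|\cA^{3/4}e^{-s\cA}(I-P)\|\,ds\le C\Lambda^{-1/4}\le CR^{-2}.
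\]
As long as $\|U\|_V\le4K_0$, Duhamel's formula and Lemma~\ref{lem:N} thus give $\|(I-P)U\|_V\le K_0+CR^{-1}$. For large $R$ it follows that $\|U(s)\|_V\le3K_0$ for all $s\ge s_0$. So the Leray--Hopf solution is strong from $s_0$ on.

\emph{Step 2: The manifold.} Choose a ball $\cZ'\supseteq\cZ$ about $0$, independent of $R$, that contains all $z$ with $\|p_z\|_V\le4K_0$. Choose $K\ge4K_0$ with $\|p_z\|_V\le K-1$ on $\cZ'$. Multiply $\cN(U,U)$ by a smooth cut-off function of $\|U\|_V^2$ that equals $1$ for $\|U\|_V\le K$.

By Lemma~\ref{lem:N}, Proposition~\ref{prop:im} applies with $L\le CR$, since $L\Lambda^{-1/4}\le CR^{-1}$. We obtain an invariant manifold $U=p_z+\Psi(p_z)$ with $\|\Psi\|_{C^1}\le CR^{-1}$ and with the tracking property \eqref{eq:track}. Over $\cZ'$ the cut-off is not active. There the equation on the manifold is
\[
\frac d{ds}p_z=-\cA p_z+PF-P\cN\big(p_z+\Psi(p_z),\,p_z+\Psi(p_z)\big).
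\]
By Proposition~\ref{prop:spec} and Lemma~\ref{lem:N} this is $\dot z=\wt T(z)$ with $\|\wt T-T\|_{C^1(\cZ')}\le CR^{-1}$. This gives (i) and (ii) in Definition~\ref{def:real}.

By Step~1 and \eqref{eq:track}, every Leray--Hopf solution converges exponentially to a solution on the manifold that eventually lies over $\cZ'$. Since $z\cdot\wt T(z)<0$ on $\cZ'\setminus\operatorname{int}\cZ$, that solution enters $\cZ$. This is (iii).
\end{proof}

\section{Prescribed global dynamics for Navier boundary conditions}\label{sec:global}

It remains to show that the systems \eqref{eq:T} are universal. Let $\mathbb B$ be the closed unit ball of $\R^m$.

\begin{prop}\label{prop:ode}
Let $(\mathbb B,X)$ be a model and $\eta>0$. There is a model $(\cZ,T)$ with $T$ of the form \eqref{eq:T} such that every vector field sufficiently close to $T$ in $C^1(\cZ)$ realizes $(\mathbb B,X)$ globally within $\eta$.
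\end{prop}

\begin{proof}
\emph{Step 1: Approximation.} After extension and mollification we may assume that $X(s)=-s+G(s)$ with $G\in C_c^\infty(\R^m)^m$, and that $s\cdot X(s)<0$ for $|s|\ge1$.

Riemann sums in the Fourier inversion formula approximate $G$ in $C^1_{\rm loc}$ by finite sums $\sum_ld_l\cos(\xi_l\cdot s+\beta_l)$ with $\sum_l|d_l|\le K$, where $K$ depends only on $G$. Furthermore
\[
\cos t=\frac e\pi\int_\R\frac{\cos b}{1+(t-b)^2}\,db .
\]
Finite Riemann sums of this integral with equal steps of size at most $1$ are bounded by $4$ on $\R$, and they approximate $\cos t$ in $C^1_{\rm loc}$. So there is a finite sum
\[
\wt G(s)=\sum_j\frac{c_j}{1+(a_j\cdot s+b_j)^2},\qquad c_j=(c_{ij})_i\in\R^m,
\]
with $|\wt G|\le4K$ on $\R^m$ that is as close to $G$ as we wish in $C^1(\{|s|\le4K+1\})$. We may therefore replace $G$ by $\wt G$ and still have $s\cdot X(s)<0$ for all $|s|\ge1$.

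\emph{Step 2: The system.} Let $0<\mu<1$ and $x=(x_1,\dots,x_m)$. Put
\[
\vartheta_i=(1-\mu)y_i+\mu\sum_jc_{ij}p_j,\qquad\theta_j=a_j\cdot x+b_jx_0,
\]
and consider $\dot x_0=1-x_0$ together with
\begin{equation}\label{eq:net}
\begin{aligned}
\dot x_i&=-x_i+\vartheta_iw_i,&\qquad\dot w_i&=1-w_i-\mu^2\vartheta_ix_i,\\
\dot y_i&=-y_i+x_iv_i,&\dot v_i&=1-v_i-\mu^2x_iy_i,\\
\dot q_j&=-q_j+\theta_jp_j,&\dot p_j&=1-p_j-\theta_jq_j .
\end{aligned}
\end{equation}
Take $z^1=(x_0,\mu x_i)$, $z^2=(w_i,v_i,q_j)$, and $z^3=(\mu y_i,p_j)$. In each line of \eqref{eq:net}, the quadratic terms rotate a pair of variables from two of these groups, at a rate that is linear in the remaining group. We bring the groups to equal length by adding variables that satisfy $\dot z=-z$. Then the system has the form \eqref{eq:T}.

\emph{Step 3: Absorption.} All solutions are bounded. Each of the pairs $(\mu x_i,w_i)$, $(\mu y_i,v_i)$, $(q_j,p_j)$ is rotated, damped at rate $1$, and forced by a unit vector. So the upper limit of its length as $t\to\infty$ is at most $1$. It follows that
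\[
\limsup|y_i|\le\limsup|x_i|\le(1-\mu)\limsup|y_i|+\mu K_1,\qquad K_1:=\max_i\sum_j|c_{ij}| .
\]
Hence $|x_i|$, $|y_i|$, and $|\vartheta_i|$ have upper limits at most $K_1$. Introduce
\[
s=\tfrac12(x+y),\qquad d=\tfrac12(x-y),\qquad\hat w_i=\mu^{-2}(w_i-1),\qquad\hat v_i=\mu^{-2}(v_i-1).
\]
Then $\dot{\hat w}_i=-\hat w_i-\vartheta_ix_i$ and $\dot{\hat v}_i=-\hat v_i-x_iy_i$. So in the new variables every solution enters the interior of a compact set $\cK$ that does not depend on $\mu$.

\emph{Step 4: The slow manifold.} In the new variables the system is polynomial, also in $\mu$, and
\[
\dot s=\frac\mu2\Big(-y+\sum_jc_jp_j+O(\mu)\Big),\qquad\dot d=-2d+O(\mu).
\]
For $\mu=0$ and fixed $s$, the equations for the other variables are triangular. First $d\to0$ and $x_0\to1$. After that the remaining equations are linear, with eigenvalues $-1$ and $-1\pm\ii\theta_j$. Thus there is a linearly stable equilibrium that attracts all solutions. At this equilibrium $y=s$ and $p_j=(1+(a_j\cdot s+b_j)^2)^{-1}$, so that $-y+\sum_jc_jp_j=X(s)$.

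Apply Lemma~\ref{lem:slow} with the small parameter $\mu/2$. Fix $\mu$ so small that its hypotheses hold with strict inequalities. Choose $\cZ$ large enough to contain the ball $\cK'$ of that lemma. The hypotheses then also hold for all fields near $T$ in $C^1(\cZ)$. By Step~3, compactness of $\cZ$, and continuous dependence, every trajectory in $\cZ$ of such a field meets $\cK$. So the realization is global.
\end{proof}

Composing Propositions~\ref{prop:array} and~\ref{prop:ode} gives the main result on Navier conditions.

\begin{theorem}\label{thm:navier}
Let $\alpha,\eta>0$, and let $X$ be a $C^1$ vector field on the closed unit ball $\mathbb B\subseteq\R^m$ that points strictly inward on the boundary. Then there are a bounded $C^\infty$-domain $\Om\subseteq\R^3$ and $f_0\in C^\infty_{c,\sigma}(\Om)$ with the following property.

For every $f$ near $f_0$ in $L^2$, the equations \eqref{eq:NS} with the Navier condition $2[D(u)\nu]_{\tan}+\alpha u=0$ realize $(\mathbb B,X)$ globally within $\eta$. In particular, every Leray--Hopf solution is eventually strong and converges exponentially in $W^{1,2}(\Om)^3$ to a solution on an $m$-dimensional $C^1$-manifold. On this manifold the flow is generated by a positive multiple of a field $\wt X$ with $\|\wt X-X\|_{C^1}<\eta$.
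\end{theorem}

\begin{corollary}
For every $\alpha>0$, Lorenz attractors and all hyperbolic attractors of flows on compact manifolds occur, up to orbit equivalence in the latter case, as attractors of the three-dimensional Navier--Stokes equations with Navier conditions in smooth bounded domains, for non-empty open sets of time independent forces. This includes every transitive Anosov flow.
\end{corollary}

\begin{proof}
Embed the manifold in some $\R^m$ and extend the field so that it contracts in the normal directions. Extend it further so that it points inward on a large ball, and rescale. Then apply Theorem~\ref{thm:navier} and argue as for Corollary~\ref{cor:strange}.
\end{proof}

\appendix
\section{Auxiliary results}

\subsection{Centre manifolds and inertial manifolds}
Let $A\ge0$ be self-adjoint in a Hilbert space $H$, let $V=D(A^{1/2})$, and consider $u'+Au=\mathcal G(u)$. An invariant set $\mathfrak M\subseteq V$ has the \emph{tracking property} if there are $C,\gamma>0$ such that for every solution $u$ there is a solution $\bar u$ in $\mathfrak M$ with
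\begin{equation}\label{eq:track}
\|u(t)-\bar u(t)\|_V\le Ce^{-\gamma t}\dist(u(0),\mathfrak M),\qquad t\ge0 .
\end{equation}
The next two results are standard, see \cite[Chapter~6]{He}, \cite{CL}, and \cite[Section~2]{Ze}.

\begin{prop}\label{prop:centre}
Let $0$ be an isolated eigenvalue of $A$ with finite dimensional eigenspace $\cH$. Let $\mathcal G(u,\pi)$ be a continuous polynomial of $u\in V$ and of a parameter $\pi$ in a Banach space, with values in the dual of $D(A^{3/8})$. Assume $\mathcal G(0,0)=0$ and $\partial_u\mathcal G(0,0)=0$.

Then $\mathcal G$ can be modified for $u$ outside a ball about $0$ so that the following holds for small $\pi$. There is a $C^2$-map $(h,\pi)\mapsto\Psi(h,\pi)\in V\cap\cH^\perp$, $h\in\cH$, such that the graph of $\Psi(\cdot,\pi)$ is invariant, contains all equilibria, and has the tracking property.
\end{prop}

\begin{prop}\label{prop:im}
Let $A$ have compact resolvent. Let $P$ be the spectral projection for $[\frac12,2]$, and let the rest of the spectrum lie in $[\Lambda,\infty)$. Let $\mathcal G$ be a $C^2$-map from $V$ to the dual of $D(A^{1/4})$ with bounded second derivative, such that $\mathcal G$ and $\mathcal G'$ are bounded by $L\ge1$.

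There are absolute constants $c_0,C_0>0$ with the following property. If $L\Lambda^{-1/4}\le c_0$, then there is a $C^1$-map $\Psi:PH\to(I-P)V$ with $\|\Psi\|_{C^1}\le C_0L\Lambda^{-1/4}$ whose graph is invariant and has the tracking property.
\end{prop}

The bound on $\Psi$ comes from the usual construction, in which $p+\Psi(p)=u(0)$ and
\[
u(t)=e^{-tA}p+\int_0^te^{-(t-s)A}P\mathcal G(u(s))\,ds+\int_{-\infty}^te^{-(t-s)A}(I-P)\mathcal G(u(s))\,ds,\qquad t\le0 .
\]
Since $\|A^{3/4}e^{-tA}(I-P)\|\le C(t^{-3/4}+\Lambda^{3/4})e^{-\Lambda t}$, the last integral is bounded by $CL\Lambda^{-1/4}$. For the same reason the right-hand side has Lipschitz constant $CL\Lambda^{-1/4}$ in the norm $\sup_{t\le0}e^{\Lambda t/2}\|u(t)\|_V$.

\subsection{Slow manifolds}

\begin{lemma}\label{lem:slow}
Let $f_0(s,r)$, $g_0(s,r)$, and $r_0(s)$ be smooth functions of $s\in\R^m$ and $r\in\R^l$. Assume that, for each $s$, the point $r_0(s)$ is a linearly stable equilibrium of $\dot r=g_0(s,r)$ that attracts all solutions. Put $X(s)=f_0(s,r_0(s))$. Let $(\cB,X)$ be a model, let $\cK\subseteq\R^{m+l}$ be compact, and let $\eta>0$.

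Then there are a ball $\cK'\supseteq\cK$ and $\mu_0>0$ such that the system
\[
\dot s=\mu f(s,r),\qquad\dot r=g(s,r)
\]
realizes $(\cB,X)$ within $\eta$, by solutions that stay in $\cK'$, whenever $0<\mu\le\mu_0$ and $\|(f,g)-(f_0,g_0)\|_{C^1(\cK')}\le\mu_0$. If $\cB$ is the unit ball and $s\cdot X(s)<0$ for $|s|\ge1$, then Definition~\ref{def:real}(iii) holds for all solutions that start in $\cK$.
\end{lemma}

\begin{proof}
Replacing $r$ by $r-r_0(s)$ changes $g$ by $O(\mu)$, so we may assume $r_0=0$. Choose $S$ such that $|s|<S-1$ on $\cB$ and on $\cK$. In the right-hand sides replace $s$ by a smooth periodic function of $s$ that equals $s$ for $|s|\le S$.

We obtain a system on a torus times $\R^l$. It is $C^1$-close on compact sets to $\dot s=0$, $\dot r=g_0$, for which $\{r=0\}$ is a compact normally attracting manifold of equilibria. By the persistence theorem (\cite{Fe}, \cite[Theorem~4.1]{HPS}) the perturbed system has an invariant graph $r=\rho(s)$ with $\|\rho\|_{C^1}\to0$ as $\mu_0\to0$. Moreover \eqref{eq:track} holds in a neighbourhood of $\{r=0\}$ that does not depend on the perturbation. On the graph we have $\dot s=\mu f(s,\rho(s))$, and $f(s,\rho(s))$ is $C^1$-close to $X$. This proves the first assertion.

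For the second, choose a tube $\{r\cdot H(s)r\le\eps_0\}$ inside that neighbourhood, where $H(s)$ is a smooth Lyapunov matrix for $\partial_rg_0(s,0)$. For small $\eps_0$ and $\mu_0$ the tube is forward invariant, and in it $s\cdot f<0$ for $1-\eps_0\le|s|\le S$. By compactness, all solutions starting in $\cK$ enter the tube within a bounded time, during which $s$ changes by $O(\mu)$. After that $|s|$ decreases until $|s|\le1-\eps_0$, and it never exceeds this value again. So the periodic modification is never felt, and \eqref{eq:track} gives the claim.
\end{proof}

\subsection{Korn's inequality}
The following combines Korn's inequality for star-shaped domains \cite{KO} with Sobolev's inequality. Both sides of the estimate scale in the same way.

\begin{prop}\label{prop:korn}
Let $G\subseteq\R^3$ be a domain that is star-shaped with respect to a ball of radius $r$ and has diameter at most $Lr$. For $U\in W^{1,2}(G)^3$ there is a rigid motion $\varrho(x)=b+\om\times x$ with
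\[
\|U-\varrho\|_{L^6(G)}+\|\nabla(U-\varrho)\|_{L^2(G)}\le C(L)\,\|D(U)\|_{L^2(G)} .
\]
\end{prop}

\end{document}
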